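\documentclass{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}{Lemma}
\newtheorem{Proposition}{Proposition}[section]

\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\C{\mathbb{C}}
\def\cC{\mathcal{C}}
\def\cE{\mathcal{E}}
\def\cG{\mathcal{G}}
\def\cK{\mathcal{K}}
\def\cL{\mathcal{L}}
\def\cM{\mathcal{M}}
\def\cO{\mathcal{O}}
\def\ord{{\rm ord}}
\def\Sym{{\rm Sym}}
\def\dbar{\bar\partial}

\begin{document}

\begin{center}
{\large\bf Uniqueness of solutions to $a^x+b^y=c^z$\\ and the difference of two perfect powers}

\bigskip

Keywords: ternary purely exponential Diophantine equation, Terai's conjecture, Pillai's equation

2020 Subject Class: 11D61, 11J86
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Let $a$, $b$, $c$ be pairwise relatively prime integers greater than one. We show that, for each $M$, a solution to $a^x+b^y=c^z$ with $c^z\le\min\{a,b,c\}^M$ is the only solution, apart from finitely many effectively computable triples $(a,b,c)$. It follows that, for every signature $(p,q,r)$, Terai's conjecture holds for all but finitely many triples with $a^p+b^q=c^r$.

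The main step is a lower bound for $|b^y-c^z|$ in a range where linear forms in logarithms give nothing. For Pillai's equation $b^y-c^z=k$ it replaces the classical estimate $\min\{y,z\}\ll\log\min\{b,c\}$ by $\min\{y,z\}\ll(\log\min\{b,c\})^{1/2+\epsilon}$.
\end{abstract}

\section{Introduction}

For pairwise relatively prime integers $a$, $b$, $c$ greater than one, let $N(a,b,c)$ be the number of solutions in positive integers to
$$a^x+b^y=c^z. \eqno{(1.1)}$$
The cases with more than two solutions are known. Miyazaki and Pink \cite{MP}, completing work of Scott and Styer and of Hu and Le, proved that $N(a,b,c)\le2$ unless $(\{a,b\},c)=(\{3,5\},2)$. Scott and Styer \cite{SS2} then treated bases with a common factor.

The cases with exactly two solutions are not known. It is conjectured in \cite{SS1} that $N(a,b,c)\le1$ apart from the family $(\{a,b\},c)=(\{2,2^n-1\},2^n+1)$ and a short list of further triples. This includes the coprime case of Bennett's conjecture \cite{Be} on the equation $a+b^y=c^z$. Up to the listed exceptions, it also includes Terai's conjecture \cite{Te}: if $a^p+b^q=c^r$ with $p,q,r\ge2$, then (1.1) has no solution other than $(p,q,r)$. The case $p=q=r=2$ goes back to Je\'smanowicz. The large literature is surveyed in \cite{LSS}. The results closest to ours are the following.

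\smallskip
(1) (Le and Miyazaki \cite{LM}) For fixed $c$, $N(a,b,c)\le1$ for all but finitely many $(a,b)$.

(2) (Miyazaki, Scott and Styer \cite{MSS}) The exceptions in (1) are effectively computable when $c$ is a prime of the form $3\cdot2^n+1$. Some other values of $c$ had been treated by Miyazaki and Pink.

(3) (Cipu and Mignotte \cite{CM}) Terai's conjecture has finitely many exceptions with $p=q=2$, $r$ odd, $a\equiv2\bmod4$ and $b\equiv3\bmod4$.

(4) (Luca \cite{Lu}) It has finitely many exceptions with $p=q=2$ and $a+bi$ equal, up to signs and order, to $(m+i)^r$.
\smallskip

Each of these fixes a base, or restricts the bases by congruences or to a special family. We ask only that one solution be small.

\begin{Theorem}
For each $M\ge1$ there are only finitely many triples $(a,b,c)$ such that $N(a,b,c)>1$ and (1.1) has a solution with $c^z\le\min\{a,b,c\}^M$. These triples are effectively computable.
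\end{Theorem}

\begin{Theorem}
Let $p,q,r\ge2$. For all but finitely many triples $(a,b,c)$ with $a^p+b^q=c^r$, the only solution to (1.1) is $(p,q,r)$.
\end{Theorem}

Theorem 1.1 also covers solutions with exponents equal to one. For instance, $a^x+b^y=(a+b)^z$ has only the obvious solution for all but finitely many coprime $a<b\le a^M$. Corollary 5.3 treats $u^m-u=v^n-v$.

The difficult case is a second solution in which $x$ is small and $y$, $z$ are large, so that $b^y$ and $c^z$ nearly coincide. Write $h=\log\max\{b^y,c^z\}$. Linear forms in two logarithms exclude such a coincidence only when $h/(yz)$ is less than a small constant (Lemma 1). The next theorem allows $h/(yz)$ to be nearly as large as $\min\{y,z\}$.

\begin{Theorem}
For each $\epsilon>0$ there is an effectively computable $\lambda_0$ with the following property. Let $b,c,y,z\ge2$ be integers with $b^y\ne c^z$, and put
$$h=\log\max\{b^y,c^z\},\qquad \lambda=\max\{\lambda_0,\ h/(yz)\}.$$
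If $\min\{y,z\}\ge\lambda^{1+\epsilon}$, then $\log|b^y-c^z|\ge h/\lambda^{2+\epsilon}$.
\end{Theorem}

\begin{Corollary}
Let $k\ne0$ and $\epsilon>0$. Every solution to $b^y-c^z=k$ in integers $b,c,y,z\ge2$ satisfies
$$\min\{y,z\}\ll_{k,\epsilon}(\log\min\{b,c\})^{1/2+\epsilon},$$
with an effective constant.
\end{Corollary}

Lemma 1 gives this with exponent $1$. We know of no earlier improvement of that exponent when all four unknowns vary; see \cite{Wa} for the history of Pillai's equation.

Theorem 1.3 is proved in Sections 3 and 4. Among $K$ powers of $c^{1/y}$ we find several which are well approximated by fractions with a common denominator. These give a point on an affine bundle over the curve $C^z-B^y=1$, and we form an interpolation determinant there. Its natural archimedean bound is too large to be useful. However, half of the primes in a long range divide the determinant to a high power, and their contribution cancels the excess.

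Several ingredients have earlier models. The determinant with two kinds of rows, and the choice of a common denominator by the pigeonhole principle, are adapted from Pasten \cite{Pa}, who builds on work of Zhang. The use of semistable bundles in place of a zero estimate comes from Faltings and W\"ustholz \cite{FW}. Our divisibility is an analogue of that found by Katz \cite{Ka} at the supersingular primes of an elliptic curve, and gains from small primes were exploited by Chudnovsky \cite{Ch}. Section 5, where we deduce Theorems 1.1 and 1.2, uses Runge's method and a form of the Thue--Siegel principle \cite{Bo}.

\section{Lemmas}

\begin{Lemma}
There is an effective absolute constant $c_0>0$ such that, if $b,c\ge2$, $h=\log\max\{b^y,c^z\}$ and $0<|b^y-c^z|\le e^{h/2}$, then $h\ge c_0yz$.
\end{Lemma}

\begin{proof}
We can assume $h$ is large. Then $b^y/c^z$ is close to $1$, so $b$ and $c$ are multiplicatively independent. Corollary 2 of Laurent \cite{La} gives
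$$-\log|y\log b-z\log c|\ll\log b\,\log c\,\log^2\Big(2+\frac y{\log c}+\frac z{\log b}\Big).$$
With $\ell=h/(yz)$ this implies $h\ll h\ell\log^2(2+4/\ell)$. Hence $\ell\gg1$.
\end{proof}

We write $\|\cdot\|$ for the distance to the nearest integer. The letter $p$ denotes a prime until the end of Section 4.

\begin{Lemma}
For each $\delta>0$ there is an effective $D_0$ such that, for $x\ge D_0$ and real $\alpha$,
$$\Big|\sum_{p\le x}e^{2\pi ip\alpha}\log p\Big|\le\delta x$$
unless $\|q\alpha\|\le D_0/x$ for some positive integer $q\le D_0$.
\end{Lemma}

\begin{proof}
This is a standard form of Vinogradov's estimate. Write $\alpha=j/q+\beta$ with $\gcd(j,q)=1$, $q\le x/\log^{10}x$ and $q|\beta|\le(\log^{10}x)/x$. If $q>\log^{10}x$, the sum is $O(x/\log x)$ by \cite[Ch.~25]{Da}. Otherwise expand in characters modulo $q$, keeping the term of a possible exceptional zero \cite[Ch.~20]{Da}. This gives the effective bound
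$$O\Big(\frac{\sqrt q}{\varphi(q)}\,\frac{x}{(1+x|\beta|)^{1/2}}+\frac x{\log x}\Big),$$
which is at most $\delta x$ unless $q$ and $x|\beta|$ are bounded.
\end{proof}

Let $y>z\ge2$ be coprime, let $g=yz$, and let $\Gamma=\{uz+vy: u,v\ge0\}$. The semigroup $\Gamma$ contains every integer $\ge g$. Given $0<\eta<1/4$, we say that $p$ is {\it good for $k$} if the least nonnegative residue of $pk$ modulo $g$ lies in $\Gamma$ and is at most $(1-\eta)g$.

\begin{Lemma}
There is an effective $D=D(\eta)\ge2$ such that, if $K/2<k\le K$, $DK\le z$ and $x\ge Dg/K$, then
$$\sum_{Dg/K<p\le x,\ p\ {\rm good\ for}\ k}\frac{\log p}p\ \ge\ \Big(\frac12-2\eta\Big)\log\frac{xK}{Dg}-O(1).$$
\end{Lemma}

\begin{proof}
By partial summation it suffices to show that the sum of $\log p$ over good $p\le x$ is at least $(\frac12-2\eta)x$ for all $x\ge Dg/K$. Let $y\bar y\equiv1\bmod z$. In terms of fractional parts, $p$ is good exactly when
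$$\{pk\bar y/z\}\le\{pk/g\}\le1-\eta.$$
This describes a triangle of area greater than $\frac12-\eta$. Minorize its indicator function by a trigonometric polynomial with mean at least $\frac12-\frac32\eta$ and degree $H=H(\eta)$. By Lemma 2 it is then enough to check that $\|q\alpha\|>D_0/x$ for
$$q\le D_0=D_0(\eta),\qquad\alpha=k\Big(\frac{n_1\bar y}z+\frac{n_2}g\Big),\qquad0<\max\{|n_1|,|n_2|\}\le H.$$
Take $D>2D_0H$, so that $qk|n_i|<z/2$. If $n_1\ne0$, then $\|q\alpha\|\ge1/z-1/(2y)>K/g$. If $n_1=0$, then $\|q\alpha\|>K/(2g)$. Both bounds exceed $D_0/x$.
\end{proof}

We write $\cM(f)$ for the Mahler measure of a polynomial. It is multiplicative, and it is at least $1$ for nonzero integer polynomials.

\begin{Lemma}
Let $f,f_1\in\C[\xi,w]$. The sum of the absolute values of the coefficients of $f$ lies between $\cM(f)$ and $2^{\deg_\xi f+\deg_wf}\cM(f)$. Also $\cM(\partial_\xi f)\le\deg_\xi f\cdot\cM(f)$. If $f$ and $f_1$ have degree at most $k$ in $w$, their Sylvester determinant $R(\xi)$ of order $2k$ satisfies $\cM(R)\le(2^k\cM(f)\cM(f_1))^k$.
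\end{Lemma}

\begin{proof}
The first statement is in \cite[Section 1.6]{BG}. The second follows by integration from the one-variable inequality of Mahler \cite{Ma}. For the third, fix $\xi$ with $|\xi|=1$, express $R(\xi)$ through the linear factors of $f$ and $f_1$, and integrate over $\xi$.
\end{proof}

\begin{Lemma}
If $a>2$, then distinct solutions $(x_1,y_1,z_1)$ and $(x_2,y_2,z_2)$ to (1.1) have $y_1z_2\ne y_2z_1$.
\end{Lemma}

\begin{proof}
Otherwise $a^{x_i}=R^{n_i}-S^{n_i}$ with $R$, $S$ coprime and, say, $n_1<n_2$. These two numbers have the same prime factors. By \cite[Lemma 4]{SS2} (or Zsigmondy's theorem), $n_1=1$, $n_2=2$ and $R+S$ is a power of $2$, at least $4$. Both $R+S$ and $R-S\equiv2\bmod4$ are powers of $a$, so $a=2$.
\end{proof}

\section{Preliminary Propositions}

In Sections 3 and 4 we fix $0<\epsilon\le1$ and suppose that $b,c,y,z$ violate Theorem 1.3. Put $\kappa=c^z-b^y$. If $\gcd(y,z)>1$, factoring gives $|\kappa|\ge e^{h/2}$. So $\gcd(y,z)=1$, and by symmetry we take $y>z$. Put
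$$g=yz,\qquad\ell=h/g,\qquad K=\lambda^{1+\epsilon/2},\qquad m=\lceil144/\epsilon\rceil.$$
Both $b^y$ and $c^z$ lie in $[e^h/2,e^h]$. By Lemma 1 and our assumptions,
$$c_0\le\ell\le K^{1-\epsilon/3},\qquad\log|\kappa|\le g/K,\qquad z\ge K\lambda^{\epsilon/2}. \eqno{(3.1)}$$
Implied constants depend only on $\epsilon$. The number $\eta$ of Lemma 3 will be chosen small in terms of $\epsilon$, and $\lambda_0$ large in terms of $\eta$.

Let $\cC$ be the affine curve $C^z-B^y=1$. Its smooth completion $\bar\cC$ has one further point, $\infty$. Put $U=C^z$ and $\tau=g^{-1}\log|U|$. Write each integer $i$ as $uz+vy$ with $0\le u<y$, and put $f_i=B^uC^v$. Then $f_i$ has pole order $i$ at $\infty$, and
$$f_{i+g}=Uf_i,\qquad|f_i|=e^{i\tau}\,|1-1/U|^{u/y}. \eqno{(3.2)}$$
The $f_i$ with $i\in\Gamma$ are a $\Z$-basis of the coordinate ring $\cO$ of $\cC$ over $\Z$. All the $f_i$ together are a $\Z$-basis of $\cK=\cO[1/C]$. We write $\deg$ for the pole order at $\infty$.

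Let $Q=\lfloor K/(4m)\rfloor$. For each integer $k\in(K/2,K]$, Dirichlet's theorem gives $q\le Q$ with $\|qf_k(b,c)\|\le1/Q$. Some $q$ occurs at least $m$ times. So there are $q\le Q$, distinct $k_1,\dots,k_m\in(K/2,K]$, and integers $a_j$ with
$$|f_{k_j}(b,c)-a_j/q|\le1/(qQ)\qquad(1\le j\le m). \eqno{(3.3)}$$
Since $K<z$, no $k_j$ lies in $\Gamma$. Introduce variables $X_1,\dots,X_m$ and put $Z_j=X_j-f_{k_j}$. Let $\zeta\in\mu_g$ multiply $B$, $C$, $X_j$ by $\zeta^z$, $\zeta^y$, $\zeta^{k_j}$. It then multiplies $f_i$ by $\zeta^i$.

Choose a rational $\theta$, with denominator $d$ prime to $y$, such that
$$3\log K\le\theta\ell\le4\log K,\qquad\hbox{and put}\quad L=\tfrac12\log(K/\theta).$$
By (3.1), $\theta\ll\log K$ and $0<L\le(1-\epsilon/6)\log K$. Let $n$ be a multiple of $d(m+1)$, and put $s=\theta n$. We take $n$ large in terms of all the preceding data. Thus any power of $n$, and any constant depending on those data, is $e^{O(n)}$.

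Let $V$ be the space of $\mu_g$-invariant polynomials $\phi\in(\cO\otimes\Q)[X_1,\dots,X_m]$ of total degree at most $n$ such that, in the expansion
$$\phi=\sum_\beta\psi_\beta Z^\beta,\qquad\psi_\beta=\sum_i\pi_{i,\beta}(\phi)f_i,$$
every $\psi_\beta$ has $\deg\psi_\beta\le s$. Here $\beta$ is a multi-index, and the $\pi_{i,\beta}$ are linear forms on $V$.

Call $(i,\gamma)$ {\it admissible} if $i\in\Gamma$, $i\le s$, $|\gamma|\le n$ and $g\mid i+\sum k_j\gamma_j$. A {\it lift} of $(i,\gamma)$ is an element of $V\otimes\C$ equal to $f_iX^\gamma$ plus terms of lower total degree. Proposition 3.1 shows that lifts exist. Any choice of one lift for each admissible pair is a basis of $V\otimes\C$, and two such bases differ by a unipotent matrix. In particular
$$N=\dim V\le\Big(\frac sg+1\Big)\binom{n+m}m. \eqno{(3.4)}$$

For a prime $p$, let $J_p$ be the set of $j$ such that $p$ is good for $k_j$. Put $\nu_p(\gamma)=\sum_{j\in J_p}\lfloor\gamma_j/p\rfloor$.

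\begin{Proposition}
Let $p$ be a prime. Each admissible $(i,\gamma)$ has a lift $\phi\in\cO[X]$, of degree at most $\gamma_j$ in each $X_j$, such that
$$\ord_p\,\pi_{i',\beta}(\phi)\ge\nu_p(\gamma)-\nu_p(\beta)-\frac{2s}{\eta g}\qquad\hbox{whenever }|i'|\le s.$$
\end{Proposition}

\begin{proof}
Let $j\in J_p$. The expansion of $f_{k_j}^p$ involves only $f_{i'}$ with $i'\equiv pk_j\bmod g$. Since $p$ is good, $f_{k_j}^p=G_j+H_j$ with $G_j\in\cO$ and $\deg H_j\le-\eta g$. Put
$$Y_j=(X_j^p-G_j)/p,\qquad Y_j'=(Z_j^p+H_j)/p.$$
By the binomial theorem, $Y_j-Y_j'\in\cK[Z_j]$. Define
$$E_\gamma=\prod_{j\in J_p}Y_j^{\lfloor\gamma_j/p\rfloor}X_j^{\gamma_j-p\lfloor\gamma_j/p\rfloor}\prod_{j\notin J_p}X_j^{\gamma_j},$$
and define $E'_\gamma$ in the same way with $Y_j'$ and $Z_j$. As $Z_j^p=pY_j'-H_j$, the $\cK$-span of the $E'_\gamma$ is a ring. It contains the $X_j$ and the $Y_j$. Comparing degrees in each variable, we see that $E_\gamma-E'_\gamma$ is a $\cK$-combination of the $E'_{\gamma'}$ with $\gamma'<\gamma$ in the componentwise order.

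Start with $f_iE_\gamma$, and treat the $\gamma'<\gamma$ in order of decreasing $|\gamma'|$. At each step subtract $uE_{\gamma'}$, where $u$ consists of the terms of degree greater than $s$ in the current coefficient of $E'_{\gamma'}$. We have $u\in\cO$ because $s\ge g$, and invariance is preserved. Multiplying the result by $p^{\nu_p(\gamma)}$ gives a lift $\phi\in\cO[X]$ with
$$\phi=p^{\nu_p(\gamma)}\sum_{\gamma'\le\gamma}u_{\gamma'}E'_{\gamma'},\qquad u_{\gamma'}\in\cK,\quad\deg u_{\gamma'}\le s.$$
The contribution of $\gamma'$ to $\psi_\beta$ contains $r=\nu_p(\gamma')-\nu_p(\beta)$ factors $H_j$. So it has degree at most $s-r\eta g$, and it is divisible by $p^{\nu_p(\gamma)-\nu_p(\beta)-r}$. It affects $\pi_{i',\beta}$ with $i'\ge-s$ only if $r\le2s/(\eta g)$.
\end{proof}

\begin{Proposition}
Each admissible $(i,\gamma)$ has a lift $\phi\in V\otimes\C$ such that, for all $i'$ and $\beta$,
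$$\log|\pi_{i',\beta}(\phi)|\le(|\gamma|-|\beta|)L-4i'/K+O(n).$$
\end{Proposition}

\begin{proof}
We first replace $f_{k_j}$ by a harmonic function. The function $T=C^{1/y}$ identifies the region $\tau>0$ with $|T|>1$, and $|T|=e^\tau$. Let $\chi$ be a fixed smooth function of $K\tau$, equal to $0$ for $K\tau\le1$ and to $1$ for $K\tau\ge2$. By (3.2), the form $\dbar(\chi f_{k_j})$ has squared $L^2$ norm $O(K)$. Its Hodge decomposition on $\bar\cC$ is
$$\dbar(\chi f_{k_j})=\omega_j+\dbar\rho_j.$$
Here $\omega_j$ is an antiholomorphic form, $\rho_j$ is a smooth function, and the two terms are orthogonal. So $\rho_j$ has Dirichlet integral $O(K)$. We may take $\rho_j$ to transform under $\mu_g$ as $f_{k_j}$ does.

The function $F_j=\chi f_{k_j}-\rho_j$ has $\dbar F_j=\omega_j$, so it is harmonic on $\cC$. On the disc $K\tau\ge2$, $\rho_j$ is therefore a series in $T^{-r}$ and $\bar T^{-r}$, with $r\equiv\pm k_j\bmod g$ and hence $r>K/2$. The bound on the Dirichlet integral shows that the coefficients are $O(e^{2r/K})$. Summing, and then using the maximum principle, we get
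$$\rho_j=O(1)\ \hbox{ for }K\tau\ge3,\qquad F_j=O(1)\ \hbox{ for }K\tau\le5. \eqno{(3.5)}$$

Let $\Omega=\sqrt{-1}\sum\bar\omega_j\wedge\omega_j\ge0$. The functions $\sum|F_j|^2$ and $\sum|\rho_j|^2+A(K\tau-4)$ satisfy $\sqrt{-1}\,\partial\dbar(\cdot)\ge\Omega$, on $\cC$ and on $K\tau\ge2$ respectively. By (3.5), for a suitable constant $A\ge1$, the first exceeds the second by at least $1$ near $K\tau=3$, and the reverse holds near $K\tau=5$. Gluing them by a regularized maximum gives a smooth function $\Phi$ on $\cC$ with
$$\sqrt{-1}\,\partial\dbar\Phi\ge\Omega,\qquad\Phi=AK\tau^++O(1),$$
where $\tau^+=\max\{\tau,0\}$. Also $\Phi-AK\tau$ is smooth at $\infty$.

Let $\cE$ be the vector bundle on $\bar\cC$ with frame $1,X_1,\dots,X_m$ over $\cC$ and frame $1,Z_1,\dots,Z_m$ near $\infty$. Sections of $\Sym^r\cE$ are polynomials of degree at most $r$. Put $R=\sqrt A\,e^L$, and declare the smooth global frame
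$$1,\qquad S_j=(X_j-F_j)/R\quad(1\le j\le m)$$
to be orthonormal. We have $\dbar S_j=-\omega_j/R$. So the Chern connection matrix is $\mathsf A-\mathsf A^*$, where the only nonzero entries of $\mathsf A$ are the closed forms $-\omega_j/R$, lying in a single row. The curvature is then $(\mathsf A-\mathsf A^*)\wedge(\mathsf A-\mathsf A^*)$, with eigenvalues $0$ and $\pm\Omega/R^2$. Hence $\Sym^r\cE$ has curvature at least $-n\Omega/R^2$ for $r\le n$.

Since $g>\deg K_{\bar\cC}$, we can fix a metric on $K_{\bar\cC}$ and a metric $e^{-\Psi_0}$ on the line bundle of the divisor $g\infty$ such that the quotient of the latter by $K_{\bar\cC}$ has positive curvature. Give the line bundle of $s\infty$ the metric $e^{-\Psi}$, where
$$\Psi=\frac n{R^2}\,\Phi+\Big(\frac s{2g}-1\Big)\log(1+|U|^2)+\Psi_0=2s\tau^++O(n).$$
(Note that $nAK/R^2=s$.) Then $\Sym^r\cE(s\infty)\otimes K_{\bar\cC}^{-1}$ has curvature bounded below by a fixed positive form, for all $r\le n$. By H\"ormander's estimate \cite[Ch.~VIII]{De}, the equation $\dbar u=\alpha$ can be solved in $\Sym^r\cE(s\infty)$ with $\|u\|_2\le C_2\|\alpha\|_2$, where $C_2$ is independent of $r$ and $n$.

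The monomials in the $S_j$ are orthogonal and have norms $e^{O(n)}$ from above and below. Also $|f_i|\le2e^{s\tau^+}$ on $\cC$. Apply the estimate to $\alpha=\dbar(f_iS^\gamma)$, which takes values in $\Sym^{|\gamma|-1}\cE(s\infty)$. (If $\gamma=0$, take $u=0$.) Then $R^{|\gamma|}(f_iS^\gamma-u)$ is holomorphic and has norm at most $R^{|\gamma|}e^{O(n)}$. Its average over $\mu_g$ is a lift $\phi$.

On the annulus $3\le K\tau\le5$ we have $S_j=(Z_j+\rho_j)/R$ and $\Psi=O(n)$. By (3.5) and the mean value inequality, $|\psi_\beta|\le R^{|\gamma|-|\beta|}e^{O(n)}$ on the circle $K\tau=4$. Finally, a nonzero $\pi_{i',\beta}(\phi)$ is the constant term of the Laurent polynomial $\psi_\beta/f_{i'}$ in $U$. Cauchy's inequality and (3.2) give the result.
\end{proof}

Put
$$r_0=\Big\lfloor\frac{n\log K}{mh}\Big\rfloor,\qquad\sigma(\beta)=\theta\Big(|\beta|-\frac{mn}{m+1}\Big)+2gr_0.$$
Then $|\sigma(\beta)|\le s$ for $|\beta|\le n$. Let $V_0$ be the subspace of $V$ on which $\deg\psi_\beta\le\sigma(\beta)$ for all $\beta$.

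\begin{Proposition}
Let $P\in\cC(\C)$ have $BC\ne0$, and let $t$ be a local parameter at $P$. Expansion at $P$ maps $V_0\otimes\C$ onto the space of polynomials in $X$ of degree at most $n$ with coefficients in $\C[t]/(t^{r_0})$.
\end{Proposition}

\begin{proof}
Let $\cC'$ be the cover of $\bar\cC$ obtained by adjoining $C^{1/d}$. It is totally ramified over $\infty$, at a point $\infty'$ where $T^{-1/d}$ is a local parameter. The action of $\mu_g$ lifts to an action of $\mu_{dg}$. Let $\cE'$ be the equivariant bundle on $\cC'$ with frame $1,X_1,\dots,X_m$ away from $\infty'$ and frame $1,T^\theta Z_1,\dots,T^\theta Z_m$ at $\infty'$. The section $1$ spans a trivial subbundle, and the quotient is a sum of $m$ copies of the line bundle of $d\theta\infty'$. So $\cE'$ has slope $d\theta m/(m+1)$.

We claim that $\cE'$ is semistable. If not, let $\cG$ be its maximal destabilizing subbundle, of rank $r\le m$. It is $\mu_{dg}$-stable, and
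$$\deg\cG>d\theta\,\frac{rm}{m+1}>d\theta(r-1). \eqno{(3.6)}$$
If $\cG$ contained $1$, its degree would be at most $d\theta(r-1)$. So $\cG$ injects into the quotient. By (3.6), each nonzero Pl\"ucker coordinate of this map has fewer than $d\theta\le dz$ zeros.

Away from $\infty'$, $\cG$ is the pullback of a $\mu_g$-stable subbundle on $\cC$. Every $\mu_g$-orbit in $\cC$ has at least $z$ points. Hence the nonzero Pl\"ucker coordinates have no zeros away from $\infty'$, and their ratios are constant. The image of $\cG$ is thus a constant $\mu_g$-stable subspace. As the $k_j$ are distinct modulo $g$, this subspace is spanned by $r$ of the $X_j$. So, away from $\infty'$, $\cG$ has a frame consisting of $r$ sections
$$X_j-u_j=Z_j+(f_{k_j}-u_j),\qquad u_j\in\cO\otimes\C.$$
Since $k_j\notin\Gamma$, the function $f_{k_j}-u_j$ has a pole at $\infty$. In the frame at $\infty'$, one coordinate of the exterior product of these sections is $\pm(f_{k_j}-u_j)T^{-\theta(r-1)}$. Therefore $\deg\cG<d\theta(r-1)$, contradicting (3.6).

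In characteristic zero, symmetric powers of a semistable bundle are semistable \cite[Section 3.2]{HL}. So
$$\mathcal F=\Sym^n\cE'\Big(d\Big(2gr_0-\frac{\theta mn}{m+1}\Big)\infty'\Big)$$
is semistable of slope $2dgr_0$. Its invariant sections form $V_0\otimes\C$. Let $\Sigma$ be the $\mu_{dg}$-orbit of a point above $P$; it has $dg$ points. Then $\mathcal F(-r_0\Sigma)$ is semistable of slope $dgr_0$, which exceeds $\deg K_{\cC'}$ for large $n$. By Serre duality its $H^1$ vanishes. So the sections of $\mathcal F$ map onto the sections over $r_0\Sigma$. Taking invariants proves the proposition.
\end{proof}

\section{Proof of Theorem 1.3}

Fix a root $\alpha=\kappa^{-1/g}$, so that $|\alpha|\le1$. For $|t|\le1$ define a point of $\cC$ by
$$P(t)=\big(\alpha^zb\,(1+t/b^y)^{1/y},\ \alpha^yc\,(1+t/c^z)^{1/z}\big).$$
For $0\le r<r_0$ and $|\beta|\le n/m$, let $\delta_{r,\beta}(\phi)$ be the coefficient of $t^rW^\beta$ in
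$$\kappa^{\lfloor2Kn/g\rfloor}\,q^n\,(g^2b^yc^z)^r\,\phi\big(P(t),\ X_j=\alpha^{k_j}(a_j/q+W_j)\big).$$
If $f_iX^\gamma$ occurs in $\phi\in V$, then $i+\sum k_j\gamma_j$ is a multiple of $g$ not exceeding $s+Kn\le2Kn$. Also $y^{2r}\binom{u/y}r$ and $z^{2r}\binom{v/z}r$ are integers for all integers $u$, $v$. So $\delta_{r,\beta}$ takes integer values on $V\cap\cO[X]$. By (3.4) and the choice of $r_0$ and $\theta$, the number $N_1$ of these forms satisfies
$$N_1\gg N. \eqno{(4.1)}$$

The forms $\pi_{i,\beta}$ with $|i|\le s$ span the dual of $V$. Indeed, the coefficients of top total degree of a nonzero $\phi$ lie in $\cO\otimes\Q$, so they have nonnegative degree. We choose a basis of the dual of $V$ in three stages.

(i) Among the $\pi_{i,\beta}$ with $\sigma(\beta)<i\le s$, choose a basis of their span. Their common kernel is $V_0$.

(ii) Add all the $\delta_{r,\beta}$. By Proposition 3.3 they are independent on $V_0$.

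(iii) Complete the basis with further $\pi_{i,\beta}$ having $|i|\le s$.

Let $\Delta$ be the determinant of these $N$ forms on a basis of lifts. It does not depend on the choice of lifts, and by Proposition 3.1 it is a nonzero integer. Each column has a multi-index $\gamma$ and each row has a multi-index $\beta$. Put
$$E_j=\sum_{\rm columns}\gamma_j-\sum_{\rm rows}\beta_j,\qquad E=\sum_jE_j\le Nn.$$
For the lifts of Proposition 3.1, an entry vanishes unless $\beta\le\gamma$. Since $\Delta\ne0$, each $E_j\ge0$.

\medskip
{\it The lower bound.} Use the lifts of Proposition 3.1 for the prime $p$. The entries in the rows (ii) have $\ord_p\ge0\ge\nu_p(\gamma)-\nu_p(\beta)-n/p$. Therefore
$$\ord_p\Delta\ge\frac1p\sum_{j\in J_p}E_j-\frac{N_1n}p-mN-\frac{2Ns}{\eta g}.$$
Multiply by $\log p$ and sum over $Dg/K<p\le g/\theta$. Over this range,
$$\sum\frac{\log p}p\le2L+O(1),\qquad\sum\log p\ll\frac g\theta.$$
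By Lemma 3, which applies by (3.1), the primes good for $k_j$ contribute at least $L-O(\eta\log K+\log D)$ to the first sum. Hence
$$\log|\Delta|\ge EL-2LN_1n-O\big(Nn(\eta\log K+\log D+1/\eta)\big). \eqno{(4.2)}$$

{\it The upper bound.} Now use the lifts of Proposition 3.2. The entries in the rows (i) and (iii) have logarithm at most $(|\gamma|-|\beta|)L+O(n)$.

Each $\delta_{r,\beta}$ is a linear combination of the $\pi_{i',\beta'}$. By subtracting a combination of the rows (i), we may discard all terms with $i'>\sigma(\beta')$. We estimate what remains by Cauchy's inequality on the polydisc $|t|\le1$, $|W_j|\le1/(qQ)$. There $\tau=\ell+O(1/K)$, by (3.1). Moreover $f_{k_j}(P(t))=\alpha^{k_j}f_{k_j}(b,c)(1+O(e^{-h}))$ and $f_{k_j}(b,c)\ll e^{K\ell}\le e^{h/3}$. So (3.3) gives $|Z_j|\le3/(qQ)$. We also have $|\kappa|^{2Kn/g}\le e^{2n}$ and $g^2b^yc^z\le e^{3h}$.

Summing a geometric series in $i'$, we find that the modified entry is at most
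$$e^{3hr_0+O(n)}\,(qQ)^{|\beta|}\max_{|\beta'|\le n}\ q^n(qQ)^{-|\beta'|}\,e^{(|\gamma|-|\beta'|)L+\sigma(\beta')\ell}.$$
Since $q\le Q$ and $Q\asymp K$, its logarithm is at most
$$(|\gamma|-|\beta|)L+3|\beta|\log K+3hr_0+O(n)+\max_{|\beta'|\le n}\big\{(n-2|\beta'|)\log K-|\beta'|L+\sigma(\beta')\ell\big\}.$$
As $\theta\ell\ge2\log K+L$, the maximum occurs at $|\beta'|=n$. It equals $-n(\log K+L)+\theta\ell n/(m+1)+2hr_0$. Using $|\beta|\le n/m$, $hr_0\le(n/m)\log K$ and $\theta\ell\le4\log K$, we obtain
$$\log|\Delta|\le EL-N_1n\Big(L+\Big(1-\frac{12}m\Big)\log K\Big)+O(Nn). \eqno{(4.3)}$$

The terms $EL$ in (4.2) and (4.3) cancel. By (4.1),
$$\frac\epsilon{12}\log K\le\Big(1-\frac{12}m\Big)\log K-L\ll\eta\log K+\log D+\frac1\eta.$$
This is false if $\eta$ is small in terms of $\epsilon$ and $\lambda_0$ is large in terms of $\eta$. Theorem 1.3 follows. \qed

\begin{proof}[Proof of Corollary 1.4]
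Take $z\le y$, and assume $z$ is large. By Theorem 1.3, either $z<\lambda^{1+\epsilon}$ or $h\le\lambda^{2+\epsilon}\log|k|$. In both cases $\lambda=h/(yz)$ and $z\ll\lambda^{1+\epsilon}$. Hence $\log\min\{b,c\}\gg h/y=z\lambda\gg z^{1+1/(1+\epsilon)}$.
\end{proof}

\section{Proof of Theorem 1.1 and further results}

We now drop the notation of Sections 3 and 4. Let $(x_1,y_1,z_1)$ and $(x,y,z)$ be distinct solutions to (1.1), with $c^{z_1}\le\min\{a,b,c\}^M$. Put $h_1=z_1\log c$. Then
$$x_1,y_1,z_1\le M,\qquad h_1/M\le\log a,\ \log b,\ \log c\le h_1. \eqno{(5.1)}$$
Our aim is to bound $h_1$, so we may assume that it is large. Implied constants depend only on $M$ unless we say otherwise. Put
$$P=(\xi_P,w_P)=(b^{y_1}/c^{z_1},\ b^y/c^z),\qquad d=z_1y-y_1z,\qquad d'=x_1z-xz_1.$$
By Lemma 5 and the symmetry of $a$ and $b$, both $d$ and $d'$ are nonzero.

\begin{Proposition}
The number $h_1$ is effectively bounded in terms of $M$, $x$, $y$, $z$.
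\end{Proposition}

\begin{proof}
Fix all six exponents. We have
$$\xi_P^{\,y}\,w_P^{-y_1}=c^{-d},\qquad(1-\xi_P)^x(1-w_P)^{-x_1}=c^{d'}. \eqno{(5.2)}$$
So one of $\xi_P$, $w_P$ is at most a fixed negative power of $c$, and so is one of $1-\xi_P$, $1-w_P$. Exchanging $a$ and $b$ if necessary, we may assume that $P$ is close to $(0,1)$. Then $d,d'>0$. Eliminating $c$ from (5.2), we see that $P$ lies on a curve
$$F(\xi)=G(w),\qquad F=\xi^{e_1}(1-\xi)^{e_2},\quad G=w^{e_3}(1-w)^{e_4},$$
where the $e_i$ are positive integers. By taking positive roots we can assume that they have no common factor. The polynomial $F$ has exactly one nonzero critical value $v_F$, namely its nondegenerate maximum on $[0,1]$. Define $v_G$ similarly.

We claim that $P$ lies on a component which passes through $(1,0)$. Suppose first that $v_F=v_G$. Suitably signed, $\sqrt{v_F-F}$ and $\sqrt{v_G-G}$ are increasing analytic functions on $[0,1]$ with the same range. Then $P$ lies on the analytic arc $\sqrt{v_F-F(\xi)}=-\sqrt{v_G-G(w)}$, which joins $(0,1)$ to $(1,0)$.

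If $v_F\ne v_G$, we show that the curve is irreducible. Let $\pi_1(\C\setminus\{0,v_F,v_G\})$ act on the product of the fibres of $F$ and $G$. The normal subgroup generated by a loop around $v_F$ acts trivially on the fibre of $G$. Its orbits on the fibre of $F$ are the sheets of an intermediate cover, branched only over $0$ and $\infty$. If this cover has degree $r$, then $F$ is an $r$th power, so $r$ divides $e_1$ and $e_2$. In the same way $G$ gives a cyclic cover whose degree $r'$ divides $e_3$ and $e_4$. Since $\gcd(r,r')=1$, a loop around $0$ permutes the $rr'$ pairs of orbits transitively. So the whole action is transitive, and the claim follows.

On the $\Q$-irreducible curve containing this component, Riemann--Roch gives a nonconstant function $\varphi$, defined over $\Q$, whose poles all lie over $(1,0)$. It is integral over both $\Q[\frac1{1-\xi},\frac w{1-\xi}]$ and $\Q[\frac1w,\frac{1-\xi}w]$. Since $\gcd(a,b)=1$, no prime divides the numerators of both $1-\xi_P$ and $w_P$. Also $w_P>1/2$. So at each place of $\Q$ the generators of one of these rings are bounded at $P$, by $1$ at a finite place and by $2$ at the infinite place. Thus $\varphi(P)$ has bounded denominator and bounded size. This leaves finitely many computable points $P$.
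\end{proof}

From now on we assume, by symmetry, that $b^y>a^x$. By (5.1), $y\asymp z$ and $x\ll y$. Put $\cL=\log(2+y/x)$.

\begin{Proposition}
There are effective constants $y_0$ and $C_1$, depending only on $M$, such that $h_1\le C_1(y/x)\cL$ whenever $y\ge y_0$.
\end{Proposition}

\begin{proof}
Suppose that $h_1>C_1(y/x)\cL$ with $C_1$ large. Put
$$u_1=x_1\log a,\qquad u=x\log a,\qquad h=z\log c,\qquad\ell=h/(yz).$$
Then $\log c=y\ell$ and $0\le z\ell-\log b\le1/y$. So $d\ell=h_1-y_1\log b+O(1)$. One of $a^{x_1}$, $b^{y_1}$ is at least $c^{z_1}/2$, and both are at least $e^{h_1/M}$. It follows that
$$|d|\ell\le\Big(1-\frac1{2M}\Big)u_1. \eqno{(5.3)}$$

{\it Step 1: two additive functions.} Let $0\ne\psi\in\Z[\xi,w]$. Define $v(\psi)$ to be the least value of $su_1+ju$ over the terms $(1-\xi)^s(1-w)^j$ in the expansion of $\psi$ at $(1,1)$.

Next let $B$, $C$ be independent variables, and substitute $\xi=B^{y_1}/C^{z_1}$, $w=B^y/C^z$. This is injective since $d\ne0$. Write $\psi=B^{i_0}C^{j_0}\psi^*$, where $\psi^*\in\Z[B,C]$ is divisible by neither $B$ nor $C$. With $W=C^z-B^y$, the products
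$$W^iB^jC^k\qquad(i,k\ge0,\ 0\le j<y) \eqno{(5.4)}$$
are a basis of $\Z[B,C]$. Give (5.4) the weight $iu+(jz+ky)\ell$, and let $\omega(\psi)\ge0$ be the greatest weight occurring in $\psi^*$.

Let $\omega_\infty(\psi)$ be the degree of $\psi$ as a polynomial in $\xi$ and $1-w$, these having weights $-d\ell$ and $u-h<0$. Suppose $B^{-i'}C^{-j'}\psi$ is a polynomial. It is homogeneous for the grading by $\Z^2/\langle(y_1,-z_1),(y,-z)\rangle$. So each of its terms (5.4) is $B^{-i'}C^{-j'}\xi^Iw^J(1-w)^i$ for some integers $I$, $J$. Distinct terms have distinct pairs $(I,i)$, so the leading terms do not cancel. Its greatest weight is therefore $\omega_\infty(\psi)-(i'z+j'y)\ell$. In particular
$$\omega(\psi)=\omega_\infty(\psi)-(i_0z+j_0y)\ell, \eqno{(5.5)}$$
and so $\omega$, like $v$, is additive on products.

The integer $\psi^*(b,c)$ is divisible by $e^{v(\psi)}$, which is a power of $a$, because $a$ is prime to $bc$. We have $\xi_P\le e^{-d\ell}$, $1-w_P=e^{u-h}$ and $0\le i_0\le y_1\deg_\xi\psi+y\deg_w\psi$. Estimating $\psi^*(b,c)$ by (5.5) and Lemma 4, we get
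$$\psi(P)\ne0\ \Longrightarrow\ v(\psi)-\omega(\psi)\le\log\cM(\psi)+O(\deg_\xi\psi+\deg_w\psi). \eqno{(5.6)}$$
The operator $\xi^sw^j\partial_\xi^s\partial_w^j/(s!\,j!)$ does not lower $i_0$ or $j_0$. It lowers $v$ by at most $su_1+ju$, and it raises $\omega_\infty$ by at most $j(h-u)$. So it lowers $v-\omega$ by at most $su_1+jh$.

\smallskip
{\it Step 2: an auxiliary polynomial.} Let $\eta=1/(4M(17M)^2)$. We distinguish two cases.

Case 1: $|d|\le\eta z$. Put $\Lambda=17M$ and $n=\lfloor\eta z/|d|\rfloor$.

Case 2: $|d|>\eta z$. Put $\Lambda=(1+1/(2M))^{1/2}$ and $n=1$.

Let $T$ be large. The number of products (5.4) of weight at most $T$ is asymptotic to $T^2/(2u\ell)$. They fall into $|d|$ classes for the grading above. The number $(z_1j+y_1(k+zi))/d$ ranges over an interval of length $O(zT/(|d|u))$, which we divide into $n$ equal parts. One class and one part then contain at least $(1+o(1))T^2/(2u\ell|d|n)$ of the products.

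After division by a common monomial in $B$ and $C$, these products become $\xi^Iw^J(1-w)^i$. Differences of the exponents $J$ are differences of the numbers just considered, and $y_1I+yJ$ varies by less than $y$. So we can arrange that
$$0\le i,J\ll T/u,\qquad0\le I\ll yT/u.$$
Any nonzero combination $\phi$ of them has $\omega(\phi)\le T$, by Step 1.

The inequality $v(\phi)\ge\Lambda T$ imposes $(1+o(1))\Lambda^2T^2/(2uu_1)$ linear conditions. The ratio of unknowns to conditions exceeds $1$ by an amount depending only on $M$. In Case 1 this follows from $z\ell\le2Mu_1$, and in Case 2 from (5.3). The coefficients of the conditions are products $\pm\binom Is\binom Jj$ with $s\le\Lambda T/u_1$. Their logarithms are $O(T\cL/h_1)$, since $yu_1/u\ll y/x$. Siegel's lemma now gives $\phi\ne0$ with $v(\phi)\ge\Lambda T$, $\omega(\phi)\le T$ and $S(\phi)\ll T$, where
$$S(\psi)=u\deg_w\psi+\frac uy\deg_\xi\psi+\frac{h_1}{\cL}\log\cM(\psi).$$

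{\it Step 3: an irreducible factor.} The functions $v$, $\omega$ and $S$ are additive, and $S$ is positive on irreducible elements of $\Z[\xi,w]$. So some irreducible factor $\psi$ of $\phi$ satisfies
$$v(\psi)-\frac{1+\Lambda}2\,\omega(\psi)\gg S(\psi)>0.$$
In particular $\psi(1,1)=0$. Put $G=v(\psi)-\omega(\psi)>0$. Then
$$G\ge\frac{\Lambda-1}2\,\omega(\psi),\qquad G\gg S(\psi). \eqno{(5.7)}$$

We claim that $G\ge8h_1$. As $\psi^*$ is not constant, $\omega(\psi)\ge\min\{u,z\ell,y\ell\}\ge h_1/M$. This proves the claim in Case 1.

In Case 2, suppose $G<8h_1$. Then $\omega(\psi)\ll h_1$, so all terms (5.4) of $\psi^*$ have $j,k\ll1$. The quotient of two terms with the same $i$ is $\xi^Iw^J$ with $Jd\ll1$. Since $|d|>\eta z$, we have $J=0$ if $y_0$ is large. Let $i$ be the least exponent of $W$ which occurs. The coefficient of $W^i$ is then a monomial times a polynomial $Q(\xi)$ with $Q(0)\ne0$. Therefore
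$$v(\psi)\le iu+u_1\deg Q\le iu+h_1\deg Q\le\omega(\psi).$$
This contradicts $G>0$, and the claim is proved.

\smallskip
{\it Step 4: a resultant.} By (5.7) and our assumption on $h_1$,
$$\log\cM(\psi)+\deg_\xi\psi+\deg_w\psi\ll G/C_1.$$
Put $s_0=\lfloor G/(4u_1)\rfloor\ge2$ and $j_1=\lfloor G/(4h)\rfloor+1$. For $s\le s_0$ and $j<j_1$, the operator of Step 1 takes $\psi$ either to $0$ or to a polynomial with $v-\omega\ge G/2$. By (5.6) and Lemma 4, all these polynomials vanish at $P$. Hence $\psi$ and $\partial_\xi\psi$ both lie in the ideal generated by $(\xi-\xi_P)^{s_0}$ and $(w-w_P)^{j_1}$.

The irreducible polynomial $\psi$ vanishes at both $(1,1)$ and $P$, so it involves both variables, and $\psi(\xi_P,w)$ is not identically zero. Thus $k=\deg_w\psi\ge j_1$. The Sylvester determinant $R(\xi)$ of $\psi$ and $\partial_\xi\psi$, of order $2k$, is a nonzero integer polynomial. If we write its matrix in powers of $w-w_P$, then $j_1$ columns are divisible by $(\xi-\xi_P)^{s_0}$. By Gauss's lemma, $(c^{z_1}\xi-b^{y_1})^{s_0j_1}$ divides $R$ in $\Z[\xi]$. So
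$$\log\cM(R)\ge s_0j_1h_1\ge G^2/(32h).$$

On the other hand, (5.7) and $G\ge8h_1$ show that $k\ll G/u$, and that $k$, $\log\cM(\psi)$ and $\log\deg_\xi\psi$ are all $O(G\cL/h_1)$. Lemma 4 gives
$$\log\cM(R)\ll G^2\cL/(uh_1).$$
Hence $h_1\ll h\cL/u\ll(y/x)\cL$. This is a contradiction if $C_1$ is large.
\end{proof}

\begin{proof}[Proof of Theorem 1.1]
If $y<y_0$, all the exponents are bounded and Proposition 5.1 applies. Let $y\ge y_0$. By Proposition 5.2 it suffices to bound $y/x$. That proposition also gives
$$\frac{z\log c}{yz}\le\frac{h_1}y\ll\cL.$$
So we may apply Theorem 1.3 to $b^y$ and $c^z$, with $\epsilon=1$ and $\lambda\ll\cL$. If $y/x$ is large, then $\min\{y,z\}\ge\lambda^2$, because $\min\{y,z\}\gg y/x$. Therefore $x\log a\ge(z\log c)/\lambda^3$. By (5.1) this gives $y/x\ll\log^3(2+y/x)$, so $y/x$ is bounded.
\end{proof}

\begin{proof}[Proof of Theorem 1.2]
Let $\chi=1/p+1/q+1/r-1$. If $\chi<0$, the equation $a^p+b^q=c^r$ has finitely many coprime solutions, by Darmon and Granville \cite{DG}. If $\chi=0$, it is classical that it has none with $a,b,c>1$; see \cite[Section 6]{DG}.

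Let $\chi>0$ and $n=2/\chi$. By Beukers \cite{Beu}, the coprime solutions are the values, at integer pairs $(s,t)$, of finitely many triples of binary forms over $\Q$. These are twists of Klein's invariants, so they have no repeated factors and have degrees $n/p$, $n/q$, $n/r$. Put $H=\max\{|s|,|t|\}$, so that $c^r\ll H^n$. If $n/p\ge3$, Roth's theorem gives $a\gg H^{1/2}$. Otherwise $q=r=2$, and $a^p=c^2-b^2>c$. The same applies to $b$. So, for some $M=M(p,q,r)$, all but finitely many of the triples satisfy $c^r\le\min\{a,b,c\}^M$. Now apply Theorem 1.1.
\end{proof}

\begin{Corollary}
For each $M$, the equation $u^m-u=v^n-v$ has only finitely many solutions with $m,n>1$, $\gcd(u,v)=1$ and $1<v<u\le v^M$. They are effectively computable.
\end{Corollary}
\setcounter{Proposition}{3}

\begin{proof}
We have $n>m$ and $u^m-v^n=u-v$. Lemma 1 gives $n\ll\log u$, so it suffices to bound $u$. If $u-v\ge\sqrt u$, apply Theorem 1.1 to $(a,b,c)=(u-v,v,u)$, which has the solutions $(1,1,1)$ and $(1,n,m)$. Otherwise $\log(u/v)\ll u^{-1/2}$, while $(u/v)^m>v^{n-m}\ge2$. So $\sqrt u\ll m\ll\log u$.
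\end{proof}

\section{Cases which remain open}

We have not proved the conjecture of \cite{SS1}, even up to finitely many exceptions. The hypothesis of Theorem 1.1 bounds the exponents of one solution and makes $\log a$, $\log b$, $\log c$ comparable. Both facts are used in Proposition 5.2. In particular, we cannot remove the condition $u\le v^M$ from the last corollary. Theorem 1.2 treats one signature at a time, and it is ineffective because it relies on \cite{DG} and on Roth's theorem. Finally, Theorem 1.3 says nothing when $h/(yz)$ exceeds $\min\{y,z\}$, so it does not settle Pillai's conjecture.

\end{document}
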